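# Tunnelling and the width of the Landau bands of a Bloch electron

Claude

*Autonomous unpublished manuscript*

**Abstract.** A weak magnetic field splits the lowest Bloch band of a planar crystal into exponentially narrow Landau bands. For a bounded periodic potential of any size with two perpendicular mirror symmetries, we find the exponent and the prefactor of this broadening. We also show that each Landau band is described, to leading order, by an almost Mathieu operator with the inverse flux.

**Résumé.** Nous calculons l'élargissement exponentiellement petit des niveaux de Landau d'un électron de Bloch en champ faible, pour un potentiel borné ayant deux axes de symétrie perpendiculaires.

## 0. Introduction

Our subject is the spectrum of the operator
$$H=a_1D_x^2+a_2(D_y+hx)^2+V(x,y)\quad\text{on }L^2(\mathbb R^2),\qquad D=-i\partial. \tag{0.1}$$
Here $a_1,a_2>0$ are fixed, and $h>0$, the magnetic flux through a lattice cell, is small. The potential $V\in L^\infty$ is real and $\mathbb Z^2$-periodic, and
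$$V(-x,y)=V(x,-y)=V(x,y). \tag{0.2}$$
After scaling, (0.1) describes an electron in any rectangular crystal with two such mirrors.

### 0.1. Landau bands

By Onsager's rule [On], the spectrum concentrates near the energies at which the Fermi curve encloses the area $2\pi h(n+\frac12)$. The electron can tunnel between the copies of this curve in neighbouring Brillouin zones, so each level should spread into an exponentially narrow band. This prediction goes back to Harper [Ha] and Zil'berman [Zi]. Azbel' [Az] and Wilkinson [Wi] argued that each band is again governed by Harper's equation, with the flux inverted.

Helffer and Sjöstrand [HS2] proved this picture for Harper's operator and for operators close to it. Their results apply to Schrödinger operators in limiting regimes, such as very deep wells or a very weak potential. For a fixed smooth potential, the Peierls substitution locates the levels and the gaps between them up to errors that are powers of $h$; see [HS3], [CHP1] and [CHP2]. Such errors are much larger than the bands. To our knowledge, neither the true exponential rate nor a lower bound for the widths has been proved outside the limiting regimes. We obtain both, together with the prefactor.

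### 0.2. The main result

Let $H_0$ be the operator (0.1) with $h=0$, and let $\lambda_1(k)\le\lambda_2(k)\le\dots$, $k\in(\mathbb R/2\pi\mathbb Z)^2$, be its band functions. Put
$$E_{\min}=\lambda_1(0,0),\qquad E_*=\min\{\lambda_1(\pi,0),\ \lambda_1(0,\pi),\ \min\lambda_2\}.$$
The bottom of the spectrum is simple and is attained only at $k=0$, so $E_*>E_{\min}$. For $E\in[E_{\min},E_*)$, let $\mathcal A(E)$ be the area of $\{\lambda_1<E\}$. Define $E_n$ by
$$\mathcal A(E_n)=2\pi h\left(n+\tfrac12\right),\qquad n=0,1,\dots$$

For real $s$, consider the nonzero solutions of $H_0u=Eu$ such that
$$u(x+1,y)=e^{ik_1}u(x,y),\qquad u(x,y+1)=e^{is}u(x,y),\qquad k_1\in\mathbb C. \tag{0.3}$$
Let $\kappa_1(s,E)$ be the least value of $|\operatorname{Im}k_1|$ that occurs. For $s=\pi$, restricting to solutions even or odd in $y$ gives two numbers $\kappa_1^\pm(E)$. Define $\kappa_2$ and $\kappa_2^\pm$ by exchanging $x$ and $y$.

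We call $E$ *regular* if $\kappa_j^+(E)\ne\kappa_j^-(E)$ for $j=1,2$. For an open dense set of potentials satisfying (0.2), $E_{\min}$ is regular, and so are all energies outside a discrete subset of $[E_{\min},E_*)$; see Proposition 2.1.

The tunnelling actions and amplitudes are
$$S_j(E)=\int_0^{2\pi}\kappa_j(s,E)\,ds,\qquad T_j=\frac{g_n\,h}{\mathcal A'(E_n)}\,e^{-S_j(E_n)/h},\qquad g_n=\frac{\sqrt{2\pi}}{n!}\left(\frac{n+\frac12}{e}\right)^{n+\frac12}.$$
The factor $g_n$ is Furry's [Fu]. It tends to $1$ as $n\to\infty$.

**Theorem 0.1.** *Let $I\subset[E_{\min},E_*)$ be a compact interval of regular energies. For small $h$, the spectrum of $H$ in $I$ is covered by the intervals $|E-E_n|\le Ch^2$. If $E_n\in I$, the part of $H$ in the $n$-th interval is unitarily equivalent to*
$$\bar E_n+M+o(T_1+T_2),$$
*where $\bar E_n=E_n+O(h^2)$ is a real number and $M$ acts on $L^2(\mathbb R)$ by*
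$$(Mg)(\theta)=T_1\big(g(\theta+\alpha)+g(\theta-\alpha)\big)+2T_2\cos(2\pi\theta)\,g(\theta),\qquad \alpha=\frac{2\pi}h .$$
*The error is in operator norm and is uniform in $n$ as $h\to0$.*

Call this part of the spectrum the $n$-th *Landau band*, and denote its diameter by $W_n$.

**Corollary 0.1.** *Uniformly for $E_n\in I$,*
$$(4-o(1))\max(T_1,T_2)\le W_n\le(4+o(1))(T_1+T_2).$$
*In particular, $-h\log W_n=\min_jS_j(E_n)+o(1)$. If $a_1=a_2$ and $V(x,y)=V(y,x)$, then the band, centred at $\bar E_n$ and divided by $T_1$, is at Hausdorff distance $o(1)$ from the spectrum of Harper's operator with frequency $\alpha$.*

Regularity cannot simply be dropped: for $V=0$ no energy is regular, and the Landau levels have zero width. We do not treat irregular energies, energies above $E_*$, or potentials without the symmetry (0.2).

### 0.3. The main tools

Floquet theory in $y$ turns $H$ into a family of operators on a cylinder, with the slowly varying coefficient $hx+\xi$. A translation by one period in $x$ is then a shift of $\xi$ by $h$. Spectral data are therefore $h$-periodic in $\xi$ and can be studied through their Fourier coefficients, as in the adiabatic method of Fedotov and Klopp [FK]. The proof rests on three lemmas.

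**The Sector Lemma** shows that, among the infinitely many Floquet modes on the cylinder, the least damped one can be degenerate only at the edge of the Brillouin zone. For real quasi-momenta, the corresponding simplicity theorem is due to Helffer and Hoffmann-Ostenhof [HH].

**The Comparison Lemma** approximates the eigenfunctions attached to one Fermi curve by Hermite functions. The relative error stays small across the forbidden region. We cut the cylinder along mirror lines, as Friedlander did in [Fr], and use the classical change of variable for two turning points [Ol1].

**The Chain Lemma** computes the tunnelling in the $x$-direction by the interaction matrix method of [HS1]. It leaves one $h$-periodic function undetermined. We find that function by applying the lemma again with $x$ and $y$ exchanged.

### 0.4. The structure of the paper

Sections 1 and 2 concern the operator without magnetic field. Section 3 introduces the one-well problem. In section 4 we state the Chain Lemma and derive Theorem 0.1. The three lemmas are proved in sections 5, 6 and 7.

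The constants $c,C>0$ and all error terms are uniform in $h$, $n$, $\xi$ and $E\in I$. The constructions are made on a slightly larger interval of regular energies, so the ends of $I$ play no role.

## 1. The periodic operator

Dividing $H$ by $a_1$, we assume that $a_1=1$. A tilde marks objects associated with the transposed data $(a_2,a_1,V(y,x))$. We write $\mathbb T=\mathbb R/\mathbb Z$ and $\mathfrak h=H^{1/2}(\mathbb T)$, and we assume $E<E_*$.

### 1.1. The form of one cell

For a bounded real function $k(x)$, put
$$\mathfrak q_k[u]=\int_{(0,1)\times\mathbb T}|\partial_xu|^2+a_2|(D_y+k(x))u|^2+(V-E)|u|^2 .$$
On either half of the cell, this form is coercive on the functions vanishing at one end of that half. Indeed, the diamagnetic inequality reduces the claim to $k=0$. Reflections then extend such a function to one that is antiperiodic in $x$, and $E<\lambda_1(\pi,0)$.

Hence, for $f,g\in\mathfrak h$, the form has a unique minimizer $u$ with traces $f$ at $x=0$ and $g$ at $x=1$. The minimum $q_k[f,g]$ is a bounded quadratic form on $\mathfrak h^2$. It is analytic in $(k,E,V)$, and
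$$\partial_Eq_k[f,g]=-\|u\|^2. \tag{1.1}$$
These forms are invariant under the conjugation $\Theta u(x,y)=\overline{u(x,-y)}$. We call its fixed points *$\Theta$-real*.

For constant $k=s$, the symmetry $x\mapsto1-x$ gives
$$q_s[f,g]=\mathsf A[f]+\mathsf A[g]-2\operatorname{Re}\mathsf B(f,g)$$
with Hermitian forms $\mathsf A$ and $\mathsf B$. The forms $\mathsf A-\mathsf B$ and $\mathsf O=\mathsf A+\mathsf B$ are the minima over the half cell $0<x<\frac12$ with, respectively, a free and a zero value at $x=\frac12$. Thus $\mathsf B\ge0$, and $\mathsf O$ is an equivalent scalar product on $\mathfrak h$.

### 1.2. Discriminants

Let $u$ solve the equation in the half cell, with $u=f$ at $x=0$ and the Neumann condition at $x=\frac12$. Let $u_1$ solve it with $u_1=u$ at $x=\frac12$ and the Neumann condition at $x=0$. Put $\mathcal Tf=u_1|_{x=0}$. By interior regularity, $\mathcal T$ is compact from $\mathfrak h$ to $C^1(\mathbb T)$.

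Testing $u-u_1$ against functions vanishing at $x=\frac12$ gives $\mathsf O(f-\mathcal Tf,g)=(\mathsf A-\mathsf B)(f,g)$, that is,
$$\mathsf O(\mathcal Tf,g)=2\mathsf B(f,g).$$
So $\mathcal T$ is nonnegative and self-adjoint with respect to $\mathsf O$. Write its eigenvalues as $2/(1+\Delta_m)$, where
$$-1<\Delta_1(s,E)\le\Delta_2(s,E)\le\dots\le+\infty .$$
The finite $\Delta_m$ are the values of $\Delta$ for which $\mathsf A-\Delta\mathsf B$ has a kernel. They are even and $2\pi$-periodic in $s$.

**Lemma 1.1.**

1. *Problem (0.3) has a nonzero solution exactly when $\cos k_1$ is one of the $\Delta_m(s,E)$.*
2. *For real $k_1$, the numbers $\lambda_m(k_1,s)-E$ and $\Delta_m(s,E)-\cos k_1$ have the same sign. In particular, $\Delta_2>1$.*
3. *Wherever $\Delta_1\le1$, we have $\partial_E\Delta_1<0$.*

*Proof.* A solution is determined by its traces $f_j$ on the circles $x=j$. The normal derivatives match exactly when $2\mathsf Af_j=\mathsf B(f_{j+1}+f_{j-1})$. This gives the first point.

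Every function on the cell is the $\mathfrak q_s$-orthogonal sum of a minimizer and a function with zero traces, and the form is positive on the latter. So the Floquet problem has the same negative index and nullity as
$$q_s[f,e^{ik_1}f]=2(\mathsf A-\cos k_1\,\mathsf B)[f].$$
This gives the second point. The inequality $\Delta_2>1$ is the case $k_1=0$, $m=2$.

If $\Delta_1=\cos k_1\le1$, then $\Delta_1$ is simple. Let $\varphi$ be its eigenvector. Then $2\mathsf B[\varphi]\,\partial_E\Delta_1=(\partial_Eq_s)[\varphi,e^{ik_1}\varphi]$, which is negative by (1.1). ∎

## 2. The complex momentum

### 2.1. Regular energies

**Lemma 2.1 (The Sector Lemma).** *For $0<s<\pi$, the largest eigenvalue of $\mathcal T$ is positive and simple. For $s=\pi$, the same holds on each of the two subspaces where $e^{i\pi y}f$ is even or odd.*

The proof is in section 5. Denote the two discriminants obtained at $s=\pi$ by $\Delta^\pm$. By Lemma 1.1 they exceed $1$, and $\Delta^\pm=\cosh\kappa_1^\pm$. At $s=0$ and $E\ge E_{\min}$, we have $\Delta_1\le1<\Delta_2$. Hence, at a regular energy, $\Delta_1(s,E)$ is simple for every real $s$.

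**Proposition 2.1.** *In the Banach space of real bounded periodic potentials satisfying (0.2), those for which $E_{\min}$ is regular form an open dense set. For each of them, the irregular energies have no accumulation point in $[E_{\min},E_*)$.*

*Proof.* By the Sector Lemma, $\Delta^\pm$ are analytic in $(E,V)$. So $\Delta^+-\Delta^-$, evaluated at $E_{\min}(V)$, is a real analytic function of $V$. The example in section 2.3 shows that it is not identically zero. The same holds for the transposed data, and this proves the first claim. The second follows from analyticity in $E$. ∎

### 2.2. Turning points

For $E\in I$, define $Q(s,E)>-\pi^2$ by $\cosh\sqrt Q=\Delta_1$. This function is analytic, and $\kappa:=\kappa_1=\sqrt{\max(Q,0)}$. Define the analytic function $\sigma(E)\in[0,\pi^2)$ by $\cos\sqrt\sigma=\tilde\Delta_1(0,E)$. It vanishes only at $E_{\min}$.

By Lemma 1.1, both $Q$ and $\cos\sqrt\sigma-\cos s$ have the sign of $\lambda_1(0,s)-E$. Both have a negative $E$-derivative at their common zeros, so their ratio is positive and analytic. Therefore
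$$Q(s,E)=(s^2-\sigma(E))\,p(s,E),\qquad |s|<2\pi-\sqrt\sigma, \tag{2.1}$$
with $p$ positive, analytic and even in $s$. Lemma 1.1 also gives
$$\mathcal A=2\int_{-\sqrt\sigma}^{\sqrt\sigma}\sqrt{-Q}\,ds,\qquad \mathcal A'=\int_{-\sqrt\sigma}^{\sqrt\sigma}\frac{-\partial_EQ}{\sqrt{-Q}}\,ds. \tag{2.2}$$
The substitution $s=\sqrt\sigma\,\tau$ shows that $\mathcal A'$ is continuous and positive on $I$, including at $E_{\min}$.

Let $\varphi(s,E)$ be a smooth $\Theta$-real eigenvector for $\Delta_1$, normalized so that
$$\mathsf B[\varphi]=\mathsf b(Q):=\frac{\sqrt Q}{\sinh\sqrt Q},\qquad \mathsf A[\varphi]=\mathsf a(Q):=\sqrt Q\coth\sqrt Q. \tag{2.3}$$
These are the coefficients of the cell form of the scalar operator $-d^2/dx^2+Q$ with constant $Q$. The family $\varphi$ is unique up to a global sign. In particular,
$$e^{-2\pi iy}\varphi(s-2\pi,E)=\pm\varphi(s,E), \tag{2.4}$$
with a sign independent of $s$.

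### 2.3. Example: separable potentials

Let $V=V_1(x)+V_2(y)$, and let $\varepsilon_m(s)$ be the band functions of $a_2D_y^2+V_2$. Then $\Delta_m(s,E)$ is half the trace of the monodromy matrix of $D_x^2+V_1$ at the energy $E-\varepsilon_m(s)$.

The numbers $\Delta^\pm$ correspond to the two edges of the first gap of $a_2D_y^2+V_2$. So all energies in $[E_{\min},E_*)$ are regular as soon as both one-dimensional operators have an open first gap. This covers $V=c_1\cos2\pi x+c_2\cos2\pi y$ for all nonzero $c_1,c_2$.

## 3. The one-well problem

### 3.1. Definition

Fix $\delta>0$ such that $\sqrt\sigma<\pi-4\delta$ on $I$. Choose a smooth, odd, nondecreasing function $\vartheta$ with $|\vartheta|\le\pi+3\delta$, equal to $s$ for $|s|\le\pi+2\delta$ and constant for $s\ge\pi+3\delta$. On $L^2(\mathbb R\times\mathbb T)$, put
$$H^0(\xi)=D_x^2+a_2\big(D_y+\vartheta(hx+\xi)\big)^2+V .$$
The operator $H^0(\xi+h)$ is a translate of $H^0(\xi)$, so its eigenvalues are $h$-periodic in $\xi$.

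We write $s=hx+\xi$ and $s_j=hj+\xi$. In this section and in section 6, the objects $Q,\kappa,\varphi,\mathsf A,\mathsf B,\Delta_m$ are evaluated at $\vartheta(s)$.

### 3.2. The comparison equation

Put $\nu=\mathcal A(E)/\pi$.

**Lemma 3.1.** *There is an odd increasing diffeomorphism $s\mapsto\eta(s,E)$ of $\mathbb R$, smooth in $(s,E)\in\mathbb R\times I$, such that*
$$\eta'^2(\eta^2-\nu)=Q .$$
*Moreover, $\eta'\asymp(1+|\eta|)^{-1}$, and $\eta''/\eta'$ and $\eta'''/\eta'$ are bounded.*

*Proof.* Define $\eta$ by $\int_0^\eta|\tau^2-\nu|^{1/2}d\tau=\int_0^s|Q|^{1/2}$. By (2.2), $\eta(\sqrt\sigma)=\sqrt\nu$. Smoothness at simple zeros of $Q$ is classical [Ol1]. For large $|s|$, $Q$ is constant, and this gives the bounds.

It remains to treat the point $(0,E_{\min})$. Consider the equation
$$\eta'(s)^2\,\frac{\eta(s)^2-\eta(\sqrt\sigma)^2}{s^2-\sigma}=p(s,E)$$
for odd holomorphic functions with bounded derivative in a small disc. The left side is analytic in $(\eta,\sigma)$, with values in the bounded even holomorphic functions. For $\sigma=0$, the equation is solved by $\eta_0=(2\int_0^s\tau\sqrt p\,d\tau)^{1/2}$. The linearization there is $z\mapsto2\sqrt p\,(\eta_0z)'/s$, which is inverted by one integration.

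The implicit function theorem gives a solution analytic in $E$. Integrating the equation over $[0,\sqrt\sigma]$ shows that $\eta(\sqrt\sigma)^2=\nu$. So this solution is the function defined above. ∎

The function $R=\eta'^{1/2}(\eta'^{-1/2})''$ is bounded. Our comparison operator is
$$\mathcal L=-\frac{d^2}{dx^2}+(Q+h^2R)(hx+\xi).$$
If $v=\eta'^{-1/2}z(\eta)$, then
$$\mathcal Lv=\eta'^{3/2}\big(-h^2z''+(\eta^2-\nu)z\big). \tag{3.1}$$
For $E=E_n$ we have $\nu=(2n+1)h$. So $\mathcal L$ annihilates
$$v^0(x)=h^{1/4}\eta'^{-1/2}\,\mathcal H_n(\eta/\sqrt h),$$
where $\mathcal H_n$ is the normalized Hermite function that is positive near $+\infty$.

We need the size of $v^0$ near the edge of the zone. Put $t_n=\sqrt{2n+1}$ and $\rho(t)=\sqrt{t^2-t_n^2}$. For $t>0$ with $t^2-t_n^2\ge c/h$, the Liouville–Green approximation [Ol2, Ch. 6] gives
$$\mathcal H_n(t)^2=\frac{g_n}{2\pi\rho(t)}\exp\Big(-2\int_{t_n}^t\rho\Big)\,(1+O(h)).$$
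The constant is read off from $\mathcal H_n(t)^2\sim2^nt^{2n}e^{-t^2}/(n!\sqrt\pi)$ as $t\to\infty$. Hence
$$v^0(x)^2=\frac{g_nh}{2\pi\kappa(s)}\exp\Big(-\frac2h\int_0^{|s|}\kappa\Big)\,(1+O(h)),\qquad \big||s|-\pi\big|\le2\delta. \tag{3.2}$$

### 3.3. The statement

Regard $|v^0|$ as a function of $|s|$. Define the weight $w(x)$ as its value at the point of $[\sqrt\sigma,\pi+2\delta]$ nearest to $|s|$.

**Lemma 3.2 (The Comparison Lemma).** *Near $I$, the spectrum of $H^0(\xi)$ consists of simple eigenvalues $d_n(\xi)=E_n+O(h^2)$, one for each level $E_n$. For $E_n\in I$ there is a $\Theta$-real eigenfunction $u_\xi$, continuous in $\xi$, such that*
$$\|u_\xi(j,\cdot)-v^0(j)\varphi(s_j)\|_{\mathfrak h}\le C\sqrt h\;w(j),\qquad j\in\mathbb Z. \tag{3.3}$$
*Moreover, uniformly for $F$ in a bounded subset of $C_b^1(\mathbb R)$,*
$$\int F(s)|u_\xi|^2\,dx\,dy=\frac1\pi\int_{-\sqrt\sigma}^{\sqrt\sigma}F(s)\,\frac{-\partial_EQ}{\sqrt{-Q}}\,ds+o(1). \tag{3.4}$$
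*Here $Q$, $\sigma$ and $\varphi$ are taken at $E_n$. In particular, $\|u_\xi\|^2=\mathcal A'(E_n)/\pi+o(1)$.*

The proof is in section 6.

## 4. The effective operator

### 4.1. Tunnelling in one direction

On $L^2(\mathbb R_\xi)$, let $(Ug)(\xi)=g(\xi-2\pi)$ and $(N_tg)(\xi)=g(\xi-th)$.

**Lemma 4.1 (The Chain Lemma).** *Near $I$, the spectrum of $H$ lies in the intervals $|E-E_n|\le Ch^2$. Let $E_n\in I$, and let $P$ be the spectral projection of the $n$-th interval. There are a unitary map $\mathcal J:L^2(\mathbb R)\to\operatorname{Ran}P$ and a constant $t_0>0$ such that*
$$\mathcal J^*H\mathcal J=d_n(\xi)\pm T_1(U+U^*)+o(T_1), \tag{4.1}$$
*and, uniformly for $|t|\le t_0$,*
$$\mathcal J^*e^{ithx}\mathcal J=F_t\,e^{-it\xi}+o(1),\qquad \mathcal J^*e^{ithy}\mathcal J=G_t(\xi)N_t+o(1). \tag{4.2}$$
*The number $F_t$ and the function $G_t$ take values in $[\frac12,1]$.*

The proof is in section 7.

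### 4.2. Tunnelling in both directions: proof of Theorem 0.1

It remains to determine $d=d_n$ with exponential accuracy. Let $\bar E_n$ be its mean value, and put $K=\mathcal J^*H\mathcal J-\bar E_n$ and $T=T_1+T_2$.

**1.** The antiunitary map $\Gamma u(x,y)=e^{-ihxy}\overline{u(y,x)}$ satisfies
$$\Gamma\tilde H\Gamma^{-1}=H,\qquad \Gamma e^{-ithx}\Gamma^{-1}=e^{ithy}.$$
The operator $\tilde H$ has the same levels $E_n$, and $\tilde T_1=T_2$. Apply the Chain Lemma to $\tilde H$, and transport the result by $\mathcal J^*\Gamma\tilde{\mathcal J}$. Let $N_t'$, $U'$ and $d'$ be the images of $e^{it\xi}$, $\pm U$ and $\tilde d_n-\bar E_n$. Then $N'_t$ is a unitary group commuting with $d'$, and
$$K=d'+T_2(U'+U'^*)+o(T_2),\qquad N_t'U'N_t'^*=e^{-2\pi it}U',$$
$$\mathcal J^*e^{ithy}\mathcal J=\tilde F_{-t}N_t'+o(1),\qquad |t|\le t_0 .$$

**2.** By (4.2), $G_tN_t=\tilde F_{-t}N'_t+o(1)$. Multiplying each side by its adjoint gives $G_t^2=\tilde F_{-t}^2+o(1)$. Both factors are at least $\frac12$, so $N_t=N_t'+o(1)$ for $|t|\le t_0$. The group property extends this to $0\le t\le1$.

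**3.** Compute $N_tKN_t^*-K$ once from (4.1) and once from step 1. Since $N_t$ commutes with $U$,
$$d(\xi-th)-d(\xi)=T_2\big((e^{-2\pi it}-1)U'+(e^{2\pi it}-1)U'^*\big)+o(T+\|K\|). \tag{4.3}$$
The function $d$ is $h$-periodic, so integration over $t\in[0,1]$ gives
$$d-\bar E_n=T_2(U'+U'^*)+o(T+\|K\|).$$
Together with (4.1), this implies $\|K\|=O(T)$.

Now integrate (4.3) against $e^{2\pi it}$. Denoting the first Fourier coefficient of $d$ by $\hat d$, we get $\hat d\,e^{2\pi i\xi/h}=T_2U'+o(T)$. Since $U'$ is unitary, $|\hat d|=T_2+o(T)$. Therefore
$$d(\xi)=\bar E_n+2T_2\cos(2\pi\xi/h+\arg\hat d)+o(T).$$

**4.** Insert this in (4.1). A translation removes the phase, and conjugation by $e^{i\xi/2}$ removes the sign if necessary. The substitution $\xi=h\theta$ then gives $M$. ∎

### 4.3. Comments

To prove Corollary 0.1, note that $M$ is unitarily equivalent to $-M$: shift $\theta$ by $\frac12$ and conjugate by $e^{i\pi\theta/\alpha}$. Thus $W_n=2\|M\|+o(T)$. Averaging $M$ over translations, or over conjugations by $e^{it\theta}$, isolates either of its two terms. So $2\max_j T_j\le\|M\|\le2T$. Finally, square symmetry gives $T_1=T_2$, and the last claim of the corollary follows from the norm estimate in Theorem 0.1.

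Suppose that $E_{\min}$ is regular. By Lemma 3.1, for some real constant $c'$,
$$S_1(E)=2\int_{\sqrt\nu}^{\eta(\pi,E)}\sqrt{\tau^2-\nu}\,d\tau=S_1(E_{\min})+\tfrac12\nu\log\nu+c'\nu+O(\nu^2).$$
The same holds for $S_2$. For fixed $n$, the amplitudes therefore take the form
$$T_j=c_{n,j}\,h^{\frac12-n}e^{-S_j(E_{\min})/h}(1+o(1)),\qquad c_{n,j}>0 .$$

## 5. The proof of the Sector Lemma

Let $0<s<\pi$, and multiply all functions by $e^{isy}$. A $\Theta$-real function $u$ is then determined by its restriction to $0\le y\le\frac12$. It is real at $y=0$, and it takes values in $e^{is/2}\mathbb R$ at $y=\frac12$.

In the real Banach space of $\Theta$-real $C^1$ traces, let $\mathcal K$ be the cone of those that map $[0,\frac12]$ into the sector
$$\Sigma=\{re^{i\theta}:\ r\ge0,\ 0\le\theta\le s/2\}.$$
Take $f\in\mathcal K\setminus\{0\}$, and let $u$ be the minimizer in the cell $0<x<1$ with trace $f$ on both sides. We show that $u(\frac12,\cdot)$ is an interior point of $\mathcal K$.

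**1.** Let $\gamma$ be the continuous $\pi$-periodic function equal to $\theta$ on $[0,s/2]$ and affine on $[s/2,\pi]$. Then $|\gamma'|\le1$, so the map $\Pi(re^{i\theta})=re^{i\gamma(\theta)}$ is $1$-Lipschitz. It preserves moduli, fixes $\Sigma$, and maps each of the lines $\mathbb R$ and $e^{is/2}\mathbb R$ into itself.

On the rectangle $(0,1)\times(0,\frac12)$, the function $\Pi u$ thus satisfies the same boundary constraints as $u$ and has no greater energy. By uniqueness of the minimizer, $u=\Pi u$. So $u$ takes values in $\Sigma$ on this rectangle.

**2.** The functions $p_1=\operatorname{Im}u$ and $p_2=\operatorname{Im}(e^{is/2}\bar u)$ are therefore nonnegative solutions of $H_0p=Ep$ in the rectangle. They are $C^1$ up to the open horizontal sides. On $y=\frac12$, the symmetry gives $u=re^{is/2}$ and $\partial_yu=i\tau e^{is/2}$ with real $r$ and $\tau$. On that side,
$$p_1=r\sin\tfrac s2,\qquad \partial_yp_1=\tau\cos\tfrac s2,\qquad p_2=0,\qquad \partial_yp_2=-\tau .$$

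If $p_1\equiv0$, then $\tau=0$. Hopf's lemma then gives $p_2\equiv0$, which contradicts $f\ne0$. In the same way, using the side $y=0$, we get $p_2\not\equiv0$. By the strong maximum principle, both functions are positive inside the rectangle.

Hopf's lemma now gives $\tau>0$. Then also $r>0$, since otherwise $p_1$ would be negative just below the side. The same argument at $y=0$ gives $\partial_yp_1>0$ and $p_2>0$ there. Together, these inequalities say that $u(\frac12,\cdot)$ is interior to $\mathcal K$.

**3.** The operator $\mathcal T$ is the composition of the map $f\mapsto u(\frac12,\cdot)$ and the analogous map for the cell $|x|<\frac12$. So it is compact and sends $\mathcal K\setminus\{0\}$ into the interior of $\mathcal K$. By the Krein–Rutman theorem [KR], the spectral radius of such an operator is a positive simple eigenvalue. Each eigenspace of $\mathcal T$ in $\mathfrak h$ with nonzero eigenvalue is spanned by $\Theta$-real $C^1$ functions. This proves the first claim.

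For $s=\pi$, each parity class is a real scalar problem on $0<y<\frac12$, with the Dirichlet condition on one side and the Neumann condition on the other. The same three steps apply with $\Sigma=[0,\infty)$ and $\Pi u=|u|$. ∎

## 6. The proof of the Comparison Lemma

### 6.1. Reduction to a Jacobi matrix

Minimizing the form of $H^0(\xi)-E$ with prescribed traces $f_j$ at $x=j$ gives a bounded tridiagonal form $J$ on $\ell^2(\mathbb Z;\mathfrak h)$. As in Lemma 1.1, it has the same negative index as $H^0(\xi)-E$, and its kernel consists of the traces of eigenfunctions. The same procedure applied to $\mathcal L$ gives a real Jacobi matrix $J_0$. It is well defined because $Q>-\pi^2$.

Write
$$f_j=v_j\varphi(s_j)+r_j,\qquad r_j\in\mathfrak h_{s_j}^\perp,\qquad \mathfrak h_s^\perp=\{r:\ \mathsf B(r,\varphi(s))=0\}.$$
On $\mathfrak h_s^\perp$ we also have $\mathsf A(r,\varphi(s))=0$. We claim that, in this decomposition,
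$$J=\begin{pmatrix}J_0+h^2L_0&hL_1^*\\ hL_1&J_\perp\end{pmatrix}, \tag{6.1}$$
where $L_0$ and $L_1$ are tridiagonal with uniformly bounded entries.

The mixed entries vanish when $s$ is frozen on each cell, so they are $O(h)$. For the scalar block, consider a cell at whose midpoint $s=m$. The reflection of the cell reverses the sign of $h$, so its scalar form is
$$\alpha_1(m,h)|v_j|^2+\alpha_1(m,-h)|v_{j+1}|^2-2\alpha_2(m,h)\operatorname{Re}(v_j\bar v_{j+1}).$$
The coefficients are smooth. The coefficient $\alpha_2$ is real because $\varphi$ is $\Theta$-real, and it is even in $h$ by the reflection. The diagonal entry at $j$ is $\alpha_1(s_j+\frac h2,h)+\alpha_1(s_j-\frac h2,-h)$, which is also even in $h$ for fixed $s_j$. By (2.3), the entries are therefore
$$2\mathsf a(Q(s_j))+O(h^2)\qquad\text{and}\qquad-\mathsf b(Q(m))+O(h^2).$$
The same computation applies to $J_0$. This proves (6.1).

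### 6.2. The other modes

Since $\Delta_2>\max(1,\Delta_1)$, we can fix $\epsilon>0$ such that $\cosh(\kappa+3\epsilon)<\Delta_2$ for all $s$ and $E$. Then $\mathsf A-\cosh(\kappa+2\epsilon)\,\mathsf B$ is uniformly coercive on $\mathfrak h_s^\perp$.

Let $\omega$ be a bounded positive sequence with $|\log(\omega_{j+1}/\omega_j)|\le\kappa(s_j)+2\epsilon$, and put $z=\omega r$. Up to $O(h)(\|z_j\|^2+\|z_{j+1}\|^2)$, the $j$-th cell contributes to $\operatorname{Re}\langle J_\perp r,\omega^2r\rangle$ the amount
$$\mathsf A[z_j]+\mathsf A[z_{j+1}]-\Big(\frac{\omega_j}{\omega_{j+1}}+\frac{\omega_{j+1}}{\omega_j}\Big)\operatorname{Re}\mathsf B(z_j,z_{j+1}).$$
Since $\mathsf B\ge0$, this is at least $c(\|z_j\|^2+\|z_{j+1}\|^2)$. Hence
$$J_\perp\ge c,\qquad \|\omega r\|\le C\|\omega J_\perp r\|. \tag{6.2}$$
Eliminating $r$ from (6.1) therefore leaves the operator
$$J_0-h^2\Lambda,\qquad \Lambda=L_1^*J_\perp^{-1}L_1-L_0=O(1).$$

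### 6.3. The eigenvalues

Let $\mathsf n(\mu,X)$ be the dimension of the spectral subspace of $X$ for $(-\infty,\mu)$, and put $\mathcal N(t)=\#\{n:(2n+1)h<t\}$. For small $\mu\ge0$,
$$\begin{aligned}\mathsf n(\mu,J_0)&\le \mathsf n(C\mu,\mathcal L)\le\mathcal N(\nu+C'\mu),\\ \mathsf n(-\mu,J_0)&\ge \mathsf n(-C\mu,\mathcal L)\ge\mathcal N(\nu-C'\mu).\end{aligned} \tag{6.3}$$

The first inequality in each line follows from the min-max principle. For the upper line, use that the minimizing interpolant of a sequence has an $L^2$ norm comparable to the $\ell^2$ norm of the sequence. For the lower line, use that $\langle\mathcal Lv,v\rangle\le0$ implies $\|v|_{\mathbb Z}\|\le C\|v\|_{H^1}\le C\|v\|$. The second inequality in each line follows from (3.1) and the form bound $\eta'^{-2}\le C(1+h^2D_\eta^2+\eta^2)$.

By section 6.2, $\mathsf n(E,H^0(\xi))=\mathsf n(0,J_0-h^2\Lambda)$. By (6.3), this number lies between $\mathcal N(\nu(E)-Ch^2)$ and $\mathcal N(\nu(E)+Ch^2)$. Since $\nu'\asymp1$, the claim about the eigenvalues follows. The diamagnetic inequality excludes spectrum below $E_{\min}$.

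### 6.4. The eigenfunction

From now on, $J_0$, $Q$ and $\varphi$ are taken at $E_n$, while $J$ is taken at $d_n(\xi)$. This changes the entries of $J$ by $O(h^2)$, so (6.1) and (6.2) still hold. The traces of the eigenfunction satisfy
$$J_0v=h^2\Lambda v,\qquad r=-hJ_\perp^{-1}L_1v .$$

The sequence $v^0_j=v^0(j)$ lies in the kernel of $J_0$. Its norm is of order $1$, because $\int (v^0)^2dx=\int\eta'^{-2}\mathcal H_n(t)^2dt$ with $\eta=\sqrt h\,t$. By (6.3), the kernel is one-dimensional, and $J_0$ has no other spectrum in $(-ch,ch)$. Normalize $u_\xi$ by the condition $v-v^0\perp v^0$. Then $u_\xi$ is $\Theta$-real and continuous in $\xi$, and
$$\|v-v^0\|_{\ell^2}+\|r\|_{\ell^2}=O(h). \tag{6.4}$$
We turn this into a relative estimate in three steps.

**1.** For $t\ge t_n$, the function $Y=-\mathcal H_n'/\mathcal H_n$ is positive and satisfies $Y'=Y^2-\rho^2$. It follows that
$$\max(\tfrac12,\rho(t))\le Y(t)\le1+\rho(t+1).$$
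Indeed, if $Y<\rho$ somewhere, then $Y$ eventually becomes negative. If $Y(t)>1+\rho(t+1)$, then $Y$ blows up before $t+1$. Finally, $Y'\le Y^2$ and $Y(t+1)\ge1$ give $Y(t)\ge\frac12$. In the variable $x$, these bounds give
$$c\sqrt h\le-\frac{(v^0)'}{v^0}=\kappa(s)+O(h^{1/4}),\qquad s\ge\sqrt\sigma . \tag{6.5}$$

Put $\|z\|_w=\sup_j\|z_j\|/w(j)$. By (6.5), the weights $\omega_j=e^{-\epsilon|j-j_0|}/w(j)$ are admissible in (6.2) for every $j_0$. Hence
$$\|\Lambda v\|_w\le C\|v\|_w,\qquad \|r\|_w\le Ch\|v\|_w .$$
These norms are finite because $w$ is bounded below for fixed $h$.

**2.** The Hermite functions satisfy $\mathcal H_n(t_n)\asymp\sup|\mathcal H_n|\asymp(n+1)^{-1/12}$; see [Sz, §§8.22, 8.91]. Since $n=O(1/h)$, this gives $\|v^0\|_w\le C$, and $w\ge ch^{1/3}$ for $|s|\le\sqrt\sigma+h$. Put $e=v-v^0$. By (6.4), $|e_j|\le Ch^{2/3}w(j)$ in this region.

**3.** Let $j_+$ be the first integer with $s_{j_+}\ge\sqrt\sigma$. The minimizing interpolant of $e$ solves $\mathcal Le=h^2\sum_i(\Lambda v)_i\delta_i$. So, for $j>j_+$,
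$$e_j=e_{j_+}\frac{v_j^0}{v^0_{j_+}}+h^2\sum_{i>j_+}\mathcal G_{ji}(\Lambda v)_i,\qquad \mathcal G_{ji}=v_j^0v_i^0\int_{j_+}^{\min(i,j)}\frac{dx}{v^0(x)^2}.$$
By (6.5), $\mathcal G_{ji}\le Ch^{-1/2}v^0_{\max(i,j)}/v^0_{\min(i,j)}$. The ratio $v^0/w$ equals $1$ on $O(1/h)$ sites to the right of $j_+$ and decreases geometrically afterwards. Hence
$$\sum_i\mathcal G_{ji}\,w(i)\le Ch^{-3/2}w(j).$$

The left tail is treated in the same way. Altogether,
$$\|e\|_w\le Ch^{2/3}+Ch^{1/2}(1+\|e\|_w).$$
Thus $\|e\|_w=O(\sqrt h)$, which proves (3.3).

### 6.5. The distribution of mass

Write $\partial_E\varphi=\beta\varphi+r'$ with $r'\in\mathfrak h_s^\perp$. The coefficient $\beta$ is real and smooth. Differentiating (2.3) gives
$$(\partial_E\mathsf A)[\varphi]=\partial_E\mathsf a(Q)-2\beta\,\mathsf a(Q),\qquad (\partial_E\mathsf B)[\varphi]=\partial_E\mathsf b(Q)-2\beta\,\mathsf b(Q).$$
Use (1.1), its scalar analogue, and (6.4). Up to errors whose absolute values sum to $O(h)$, the mass of $u_\xi$ in the $j$-th cell is
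$$\int_j^{j+1}(-\partial_EQ)(v^0)^2\,dx+2\beta(s_j)\big[v^0(v^0)'\big]_j^{j+1}.$$
Multiply by $F(s_j)$ and sum over $j$. Summation by parts shows that the second term contributes $O(h)$. So the left side of (3.4) equals
$$\int F\,(-\partial_EQ)\,\eta'^{-2}\,\mathcal H_n(t)^2\,dt+O(h),\qquad \eta=\sqrt h\,t .$$

Under the measure $\mathcal H_n^2\,dt$, the odd moments of $\eta$ vanish. The three-term recurrence shows that the moment of order $2m$ is $\binom{2m}m(\nu/4)^m+O(h)$. The leading terms are the moments of the measure
$$\frac{d\eta}{\pi\sqrt{\nu-\eta^2}}=\frac{\eta'^2\,ds}{\pi\sqrt{-Q}} .$$
The method of moments, applied along sequences on which $E_n$ converges, now gives (3.4). ∎

## 7. The proof of the Chain Lemma

Floquet theory in $y$ represents $H$ as the direct integral, over $\zeta\in[0,2\pi)$, of the operators
$$H(\zeta)=D_x^2+a_2(D_y+s)^2+V\quad\text{on }L^2(\mathbb R\times\mathbb T),\qquad s=hx+\zeta .$$
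Choose a smooth even cutoff $\chi$, equal to $1$ for $|s|\le\pi+\delta$ and supported in $|s|<\pi+2\delta$. Put $\chi_l=\chi(s-2\pi l)$. On the support of $\chi_l$, the operator $H(\zeta)$ coincides with
$$H^{(l)}=e^{-2\pi ily}H^0(\zeta-2\pi l)\,e^{2\pi ily}.$$

### 7.1. Location of the spectrum

On cells where $\operatorname{dist}(s,\pi+2\pi\mathbb Z)\le3\delta$, we have $\Delta_1\ge1+c$. So the form of $H(\zeta)-E$ is uniformly coercive on these cells. Let $\beta(s)$ be a smooth periodic cutoff supported in this region and equal to $1$ where the distance is at most $2\delta$.

Suppose that $\|f\|=1$ and $\|(H(\zeta)-E)f\|\le h$. The localization formula gives
$$c\big(\|\beta f\|^2+\|\partial_x(\beta f)\|^2\big)\le\operatorname{Re}\langle(H(\zeta)-E)f,\beta^2f\rangle+Ch^2\le h\|\beta f\|+Ch^2 .$$
So $f$ and $\partial_xf$ have norm $O(h)$ on the union of the supports of the $\partial_x\chi_l$. The commutators $[D_x^2,\chi_l]$ carry one more factor $h$. Hence
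$$\sum_l\|(H^{(l)}-E)\chi_lf\|^2\le C\big(\|(H(\zeta)-E)f\|^2+h^4\big). \tag{7.1}$$
Together with the Comparison Lemma, this proves the first claim. In particular, the $n$-th interval is at distance at least $ch$ from the rest of the spectrum.

### 7.2. The interaction of neighbouring wells

Put $\psi_\xi=\chi(hx+\xi)u_\xi/\|\chi u_\xi\|$. For fixed $\zeta$, let
$$\phi_l=e^{-2\pi ily}\psi_{\zeta-2\pi l}=\chi_l\,u^{(l)},\qquad d^{(l)}=d_n(\zeta-2\pi l).$$
Here $u^{(l)}$ is an eigenfunction of $H^{(l)}$ with eigenvalue $d^{(l)}$. By (3.4), $\|\chi u_\xi\|^2=\mathcal A'/\pi+o(1)$.

In each cell, the $H^1$ norm of a solution is bounded by the norms of its traces. Also, $\kappa(2\pi-s)=\kappa(s)$. So (3.2) and (3.3) give
$$\langle\phi_l,\phi_{l+1}\rangle=O(T_1/h),\qquad \|(H(\zeta)-d^{(l)})\phi_l\|^2=O(e^{-c/h}T_1). \tag{7.2}$$
For the same reason,
$$\langle(H(\zeta)-d^{(l)})\phi_l,\phi_l\rangle=\|(\partial_x\chi_l)u^{(l)}\|^2=o(T_1).$$
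The supports of $\phi_l$ and $\phi_m$ are disjoint for $|l-m|\ge2$.

To compute the interaction of neighbours, it suffices to take $l=0$. Put
$$\mathcal W(x)=\int_{\mathbb T}\big(u^{(0)}\,\partial_x\overline{u^{(1)}}-\partial_xu^{(0)}\,\overline{u^{(1)}}\big)\,dy .$$
For $|s-\pi|\le2\delta$, we have $\mathcal W'=(d^{(0)}-d^{(1)})\int u^{(0)}\overline{u^{(1)}}\,dy=O(h^2T_1)$. So $\mathcal W$ varies by $O(hT_1)$ in this region. Integration by parts gives
$$\langle(H(\zeta)-d^{(0)})\phi_0,\phi_1\rangle=\int_{s>\pi}(\partial_x\chi_0)\,\mathcal W\,dx=-\mathcal W(j)+O(hT_1),$$
where $j$ is an integer with $s_j=\pi+O(h)$.

Express the normal derivatives at $x=j$ through the cell form. The terms containing $\mathsf A$ cancel. Denoting the traces of $u^{(l)}$ by $f_j^{(l)}$, we obtain
$$\mathcal W(j)=\mathsf B(f_j^{(0)},f_{j+1}^{(1)})-\mathsf B(f_{j+1}^{(0)},f_j^{(1)})+O(hT_1).$$
Now insert (2.3), (2.4), (3.2) and (3.3). With $\kappa=\kappa(\pi)$,
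$$\mathcal W(j)=\pm\frac{\kappa}{\sinh\kappa}\,(e^\kappa-e^{-\kappa})\cdot\frac{g_nh}{2\pi\kappa}\,e^{-S_1/h}\cdot\frac\pi{\mathcal A'}\,(1+o(1))=\pm T_1(1+o(1)). \tag{7.3}$$
The sign is $(-1)^n$ times the sign in (2.4). It does not depend on $\zeta$ or $l$.

### 7.3. A basis of the band

Let $\Psi(\zeta)$ map the standard basis of $\ell^2(\mathbb Z)$ to $(\phi_l)$, and let $P(\zeta)$ be the fibre of $P$. We omit $\zeta$ in the following estimates. By (7.2),
$$\|(H-E_n)(1-P)\Psi\|\le Ch^2\|(1-P)\Psi\|+C(e^{-c/h}T_1)^{1/2}.$$
The left side is at least $ch\|(1-P)\Psi\|$. Thus both norms are $O(e^{-c'/h}T_1^{1/2})$. Replacing $\Psi$ by $P\Psi$ therefore changes $\Psi^*\Psi$ and $\Psi^*(H-E_n)\Psi$ by $o(T_1)$.

The range of $P\Psi$ is the whole range of $P$. Otherwise, some unit vector $f\in\operatorname{Ran}P$ would be orthogonal to all the $\phi_l$. Then $\chi_lf\perp u^{(l)}$, and so $\|(H^{(l)}-E_n)\chi_lf\|\ge ch\|\chi_lf\|$ for every $l$. This contradicts (7.1), since $\|(H-E_n)f\|\le Ch^2$.

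Consequently, $\mathcal J=P\Psi(\Psi^*P\Psi)^{-1/2}$ is unitary onto $\operatorname{Ran}P$, and $\|\mathcal J-\Psi\|=o(1)$. We have $\Psi^*P\Psi=1+O(T_1/h)$ and $\Psi^*(H-E_n)\Psi=O(h^2)$. So the orthonormalization changes the latter matrix only by $O(hT_1)$. By section 7.2, $\mathcal J^*H\mathcal J$ equals, up to $o(T_1)$ in norm, the Jacobi matrix with diagonal $(d^{(l)})$ and constant off-diagonal entry $\pm T_1$.

Take the direct integral over $\zeta$, and identify $(\zeta,l)$ with $\xi=\zeta-2\pi l$. This gives (4.1), and $\Psi$ becomes
$$(\Psi g)(x,y)=\frac1{\sqrt{2\pi}}\int_{\mathbb R}g(\xi)\,e^{i\xi y}\,\psi_\xi(x,y)\,d\xi .$$

### 7.4. The two exponentials

To prove (4.2), we may replace $\mathcal J$ by $\Psi$ and neglect the overlaps of different wells, which are exponentially small. By (3.4), we may then replace $\psi_\xi$ by $\hat u_\xi=u_\xi/\|u_\xi\|$.

Since $e^{ithx}=e^{-it\xi}e^{it(hx+\xi)}$, the first operator in (4.2) is, up to $o(1)$, multiplication by
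$$e^{-it\xi}\int e^{it(hx+\xi)}|\hat u_\xi|^2\,dx\,dy .$$
By (3.4), the integral equals $F_t+o(1)$, where $F_t$ is the Fourier transform of an even probability measure on $(-\pi,\pi)$ that does not depend on $\xi$. Hence $F_t\in[\frac12,1]$ for $|t|\le\frac13$.

Multiplication by $e^{ithy}$ shifts $\xi$ by $th$ in the formula for $\Psi g$. This gives the second formula in (4.2), with $G_t(\xi)=\langle\hat u_{\xi-th},\hat u_\xi\rangle$. This number is real because both functions are $\Theta$-real. For the same reason, $\partial_\xi\hat u_\xi\perp\hat u_\xi$.

The eigenvalue $d_n$ is isolated by a gap of size at least $ch$, and $\partial_\xi H^0$ is uniformly $H^0$-bounded. Perturbation theory therefore gives $\|\partial_\xi\hat u_\xi\|\le C/h$. So $1\ge G_t\ge1-C|t|$, and the lemma follows for small $t_0$. ∎
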